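\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{conjmain}[main]{Conjecture}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rmk}[lem]{Remark}
\newtheorem{example}[lem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\comb}{\mathsf{comb}}

\begin{document}

\title{Integrality of mirror maps from a congruence for multinomial sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, elementary proof that the mirror map of a Batyrev pair of Calabi--Yau hypersurfaces has integer Taylor coefficients. For Greene--Plesser pairs, Ganatra, Hanlon, Hicks, Pomerleano and Sheridan deduced this from homological mirror symmetry. The argument here applies to every reflexive polytope and uses no symplectic geometry or Hodge theory. It consists of differentiating a congruence between the expansion coefficients of one rational function.
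\end{abstract}

\maketitle

\section{Introduction}

\subsection{Integrality of mirror maps}

A mirror map is the exponential of a quotient of two hypergeometric series, so nothing in its definition suggests that its coefficients are integers. The basic example comes from hypersurfaces of degree $n$ in $\mathbb{CP}^{n-1}$. There the mirror map is $T\mapsto T\phi(T)^n$, with
\begin{equation}\label{eq:hyp}
\phi(T)=\exp\left(\frac{\sum_{k\ge1}\frac{(nk)!}{k!^n}\bigl(H(nk)-H(k)\bigr)T^k}{\sum_{k\ge0}\frac{(nk)!}{k!^n}T^k}\right),
\qquad H(k):=\sum_{i=1}^k\frac1i .
\end{equation}
Integrality of $\phi^n$ is due to Lian--Yau for prime $n$ \cite{LY}, and to Zudilin for prime powers \cite{Zud}. Krattenthaler--Rivoal showed that $\phi$ itself is integral for every $n$ \cite{KR}.

Batyrev and van Straten predicted the same behaviour for the toric mirror families. We use the explicit form of their prediction given in \cite[Section 1.1]{GHHPS}, but set up the notation for slightly more general data.

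Throughout, $M$ is a lattice, $\Delta\subset M_\R$ is a lattice polytope whose interior $\Delta^\circ$ satisfies $\Delta^\circ\cap M=\{0\}$, and $P$ is a subset of $\partial\Delta\cap M$. Put $|u|:=\sum_{q}u_q$ for $u\in\Z^P$. For $p\in P$, define
\begin{align*}
K&:=\Bigl\{u\in\Z^P:\textstyle\sum_{q\in P}u_q\,q=0\Bigr\},\\
K_{\ge0}&:=K\cap\Z_{\ge0}^P,\\
K_p&:=\{u\in K: u_q\ge0\text{ for all }q\ne p\},
\end{align*}
and let $K_+$ be the sum of the monoids $K_p$. We write $r^u=\prod_q r_q^{u_q}$. By Lemma \ref{lem:cones} below, $|u|\ge 0$ on each $K_p$, and formal series in the $r^u$ with $u\in K_+$ can be multiplied. Set
\begin{align*}
\comb(u)&:=\frac{|u|!}{\prod_q u_q!}&&\text{for }u\in\Z_{\ge0}^P,\\
\comb_p(u)&:=(-1)^{u_p+1}\,\frac{|u|!\,(-u_p-1)!}{\prod_{q\ne p}u_q!}&&\text{for }u\in K_p\setminus K_{\ge0}.
\end{align*}
The series that enter the mirror map are
\begin{align*}
\tau&:=\sum_{u\in K_{\ge0}}\comb(u)\,r^u,\\
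\tau_p&:=\sum_{u\in K_{\ge0}}\comb(u)\bigl(H(|u|)-H(u_p)\bigr)\,r^u,\\
\gamma_p&:=\sum_{u\in K_p\setminus K_{\ge0}}\comb_p(u)\,r^u,\\
\phi_p&:=\exp\left(\frac{\tau_p+\gamma_p}{\tau}\right)\in\Q[[K_p]].
\end{align*}
The mirror map itself is the substitution $r^u\mapsto r^u\prod_p\phi_p^{u_p}$.

\begin{conjmain}[{\cite[Conjecture 6.3.4]{BvS}, \cite[Conjecture A]{GHHPS}}]\label{conj:int}
Let $\Delta$ be reflexive, and let $P$ consist of those lattice points of $\partial\Delta$ that are not interior to a facet. Then $\prod_{p\in P}\phi_p^{u_p}\in\Z[[K_+]]$ for every $u\in K$.
\end{conjmain}

The closest earlier result is \cite[Theorem B]{GHHPS}. It establishes the conjecture when $\Delta$ is a simplex (the Greene--Plesser case) which admits a suitable toric resolution (the MPCS condition). That proof passes through homological mirror symmetry with integer coefficients. It was stated subject to foundational assumptions, which according to \cite{BS} have since been verified.

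Arithmetic methods have reached other cases. Delaygue's criterion \cite{Del} applies when $K_{\ge0}$ is a free monoid and $\gamma_p=0$. Beukers--Vlasenko treat one-parameter families with a large symmetry group, away from finitely many primes \cite[Corollary 7.11]{BV3}. Bleau--Sheridan \cite{BS} survey these results and extend the conjecture. They also report that the thesis of Schug, which we have not seen, handles a broad class of complete intersections by an approach of Jockers--Mayr.

We prove the following.

\begin{main}\label{thm:int}
Let $\Delta$ be a lattice polytope with $\Delta^\circ\cap M=\{0\}$, and let $P\subset\partial\Delta\cap M$. Then
\[
\phi_p\in\Z[[K_p]]\qquad\text{for all }p\in P.
\]
In particular, Conjecture \ref{conj:int} holds.
\end{main}

\begin{rmk}
Theorem \ref{thm:int} contains the integrality theorem \cite[Theorem B]{GHHPS}, with the simplex, MPCS and foundational hypotheses all removed. The equivalence of categories in \cite[Theorem C]{GHHPS} is a separate statement. We neither use it nor reprove it.
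\end{rmk}

\begin{example}
Let $P$ consist of a basis of $\Z^{n-1}$ together with minus its sum, and let $\Delta$ be the convex hull of $P$. Every $\phi_p$ is then the series \eqref{eq:hyp} in the variable $T=\prod_q r_q$. So Theorem \ref{thm:int} recovers the integrality of $\phi$ from \cite{KR}, whereas \cite{GHHPS} obtains that of $\phi^n$.
\end{example}

\subsection{Overview of the proof}

Consider the expansion
\begin{equation}\label{eq:f}
\frac{1}{f}=\sum_{m\in M}a_m(r)\,x^m,\qquad\text{where}\quad f=1-\sum_{q\in P}r_q\,x^q .
\end{equation}
Its constant term $a_0$ is $\tau$. We look instead at the coefficients along the ray through $p$. Each coefficient of the series $B(N)=r_p^{-N}a_{Np}$ turns out to be a polynomial in $N$, and
\[
B(N)=\tau+N(\tau_p+\gamma_p)+O(N^2).
\]
Now let $\ell$ be a prime, and let $\sigma$ be the substitution $r_q\mapsto r_q^\ell$. In Section \ref{sec:cartier} we prove a congruence for the $a_m$ which gives
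\[
\sigma(\tau)\,B(\ell N)\equiv\tau\,\sigma(B(N))\pmod{\ell N}\qquad\text{for }N=\ell^s .
\]
In Section \ref{sec:proof} we divide by $N$ and let $N\to0$ in $\Z_\ell$. The result is Dwork's criterion for $\phi_p$ to be $\ell$-integral. Appendix \ref{sec:ci}, which is not needed for Theorem \ref{thm:int}, carries the argument over to complete intersections.

Several ingredients are known, although we prove all of them. Congruences between expansion coefficients, and the use of their $\ell$-adic limits, go back to Katz \cite{Katz}. Lemma \ref{lem:cartier} is the computation in the proof of \cite[Proposition 3.3]{BV1}. For odd $\ell$, Proposition \ref{prop:cong} is essentially contained in the theory of Beukers--Vlasenko \cite{BV1,BV2}, who also use these coefficients in their work on symmetric families \cite{BV3}. The series $B$ is the one familiar from the Frobenius method (see \cite[Section 6.3.4]{CK}), and Lemma \ref{lem:dwork} is due to Dieudonn\'e and Dwork.

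We have not found the remaining two steps in the literature. One is the direct passage from this congruence to the integrality of $\phi_p$ for all $(\Delta,P)$. The other is the determinant induction of Lemma \ref{lem:det}, which replaces the construction of a unit-root crystal and also covers $\ell=2$.

\section{Computations with the Cartier operator}\label{sec:cartier}

In this section we fix a prime $\ell$. We introduce the Cartier operator in Section \ref{subsec:setup}, determine its effect on pole orders in Section \ref{subsec:poles}, and deduce the congruence in Section \ref{subsec:cong}.

\subsection{Formal expansions}\label{subsec:setup}

Let $R=\Z[[r_q]]_{q\in P}$, and let $\fm\subset R$ be the ideal generated by the $r_q$. The endomorphism $\sigma:r_q\mapsto r_q^\ell$ satisfies $\sigma(c)\equiv c^\ell \pmod \ell$ for all $c\in R$.

Let $A=\Z[M][[r_q]]_{q\in P}$ be the ring of power series in the $r_q$ whose coefficients are Laurent polynomials in $x$. Infinite sums in $R$ and $A$ are taken $\fm$-adically; note that the ideals $\ell^sR$ are closed. Each $F\in A$ can be written as $\sum_{m\in M}[F]_m\,x^m$ with $[F]_m\in R$. The \emph{Cartier operator} is the continuous $R$-linear map
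\[
\cC:A\to A,\qquad \cC(F):=\sum_{m\in M}[F]_{\ell m}\,x^m .
\]
It satisfies
\begin{equation}\label{eq:proj}
\cC\bigl(F(x)\,G(x^\ell)\bigr)=\cC(F)\cdot G(x).
\end{equation}

\begin{defn}
A Laurent polynomial $f\in R[M]$ is \emph{admissible} if it is supported in $\Delta$ and $f\equiv1\pmod\fm$. Such an $f$ is a unit in $A$, and for $k\ge0$ we set
\[
\Omega_k(f):=\left\{\frac{Q}{f^{k+1}}:Q\in R[M]\text{ is supported in }(k+1)\Delta^\circ\right\}\subset A .
\]
\end{defn}

Applying $\sigma$ to the coefficients of $f$ gives another admissible polynomial $f^\sigma$. The hypothesis $\Delta^\circ\cap M=\{0\}$ says that
\begin{equation}\label{eq:rank1}
\Omega_0(f)=R\cdot\frac1f .
\end{equation}

\subsection{Pole orders}\label{subsec:poles}

\begin{lem}\label{lem:cartier}
Let $f$ be admissible, $F\in\Omega_k(f)$, and $k'=\lfloor k/\ell\rfloor$. Then
\[
\cC(F)=\sum_{i\ge0}\ell^iF_i\qquad\text{for some }F_i\in\Omega_{k'+i}(f^\sigma).
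\]
\end{lem}

\begin{proof}
By convexity, $a\Delta^\circ+b\Delta\subset(a+b)\Delta^\circ$ for $a>0$ and $b\ge0$. Since $k+1\le\ell(k'+1)$, we can multiply the numerator and denominator of $F$ by a power of $f$ to write $F=Q/(f^\ell)^{k'+1}$, with $Q$ supported in $\ell(k'+1)\Delta^\circ$.

We have $f^\ell=f^\sigma(x^\ell)-\ell g$, where $g\in R[M]$ is supported in $\ell\Delta$ and has coefficients in $\fm$. The binomial series and \eqref{eq:proj} give
\[
F=\sum_{i\ge0}\ell^i\binom{k'+i}{i}\frac{Qg^i}{f^\sigma(x^\ell)^{k'+i+1}},
\qquad
\cC(F)=\sum_{i\ge0}\ell^i\binom{k'+i}{i}\frac{\cC(Qg^i)}{(f^\sigma)^{k'+i+1}} .
\]
Finally, $Qg^i$ is supported in $\ell(k'+i+1)\Delta^\circ$, so $\cC(Qg^i)$ is supported in $(k'+i+1)\Delta^\circ$.
\end{proof}

\subsection{The congruence}\label{subsec:cong}

For $m\in M$, consider the alternating $R$-bilinear form
\[
D_m(F,G):=[F]_0\,[G]_m-[F]_m\,[G]_0
\]
on $A$. By construction, $D_{\ell m}(F,G)=D_m(\cC F,\cC G)$.

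\begin{lem}\label{lem:det}
Let $f$ be admissible, $F\in\Omega_j(f)$ and $G\in\Omega_k(f)$. For all $m\in M$ and $s\ge0$,
\[
\ell^{j+k}D_{\ell^sm}(F,G)\in\ell^{s+1}R .
\]
\end{lem}

\begin{proof}
If $j=k=0$, the left side vanishes by \eqref{eq:rank1}. If $j+k\ge1$ and $s=0$, there is nothing to prove. For the remaining cases we induct on $s$, treating all $f$, $j$, $k$ at once.

Let $j+k\ge1$ and $s\ge1$, and put $j'=\lfloor j/\ell\rfloor$ and $k'=\lfloor k/\ell\rfloor$. Lemma \ref{lem:cartier} provides $F_a\in\Omega_{j'+a}(f^\sigma)$ and $G_b\in\Omega_{k'+b}(f^\sigma)$ such that
\[
\ell^{j'+k'}D_{\ell^sm}(F,G)=\ell^{j'+k'}D_{\ell^{s-1}m}(\cC F,\cC G)
=\sum_{a,b\ge0}\ell^{(j'+a)+(k'+b)}D_{\ell^{s-1}m}(F_a,G_b).
\]
Every term on the right lies in $\ell^sR$, by the inductive hypothesis applied to $f^\sigma$. Since $j+k\ge j'+k'+1$, the claim follows.
\end{proof}

\begin{prop}\label{prop:cong}
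Let $f$ be admissible, and put $a_m=[1/f]_m$. For all $m\in M$ and $s\ge0$,
\[
\sigma(a_0)\,a_{\ell^{s+1}m}\equiv a_0\,\sigma(a_{\ell^sm})\pmod{\ell^{s+1}R}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:cartier}, $\cC(1/f)=\sum_i\ell^iF_i$ with $F_i\in\Omega_i(f^\sigma)$. The difference between the two sides of the congruence is
\[
D_{\ell^sm}\bigl(1/f^\sigma,\cC(1/f)\bigr)=\sum_{i\ge0}\ell^iD_{\ell^sm}(1/f^\sigma,F_i).
\]
As $1/f^\sigma\in\Omega_0(f^\sigma)$, each term lies in $\ell^{s+1}R$ by Lemma \ref{lem:det}.
\end{proof}

\section{Proof of Theorem \ref{thm:int}}\label{sec:proof}

\subsection{The monoids}

Fix $p\in P$. Since $p\ne0$, an element $u\in K$ is determined by its entries $u_q$ with $q\ne p$. Setting $r_p=1$ therefore identifies $\Q[[K_p]]$ with a subring of the ordinary power series ring $\Q[[r_q]]_{q\ne p}$, compatibly with $\sigma:r^u\mapsto r^{\ell u}$.

Part (1) of the next lemma is \cite[Lemma 9.2]{BV3} in our setting. Part (2) serves only to define the ring in Conjecture \ref{conj:int}.

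\begin{lem}\label{lem:cones}
\leavevmode
\begin{enumerate}
\item If $u\in K_p$, then $|u|\ge0$.
\item The monoid $K_+$ is finitely generated, and some linear function is positive on $K_+\setminus\{0\}$. Hence $\Z[[K_+]]$ is a ring, containing each $\Z[[K_p]]$ as a subring.
\end{enumerate}
\end{lem}

\begin{proof}
(1) As $p\in\partial\Delta$ and $0\in\Delta^\circ$, there is a linear function $w$ with $w(p)=1$ and $w\le1$ on $\Delta$. Then $0=\sum_qu_q\,w(q)\le|u|$.

(2) Each $K_p$ is finitely generated by Gordan's lemma. Choose a Euclidean norm on $M_\R$; we claim that $\sum_qu_q\|q\|>0$ for nonzero $u\in K_p$. This is clear if $u_p\ge0$. Otherwise, apply the triangle inequality to $-u_p\,p=\sum_{q\ne p}u_q\,q$. The inequality is strict, because no other point of $\partial\Delta$ lies on the ray through $p$.
\end{proof}

\subsection{Interpolating the expansion coefficients}

From now on $f$ and $a_m$ are as in \eqref{eq:f}; this $f$ is admissible. Define
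\[
B(t):=\sum_{u\in K_p}c_u(t)\,r^u,\qquad\text{where}\quad
c_u(t):=\frac{\prod_{i=u_p+1}^{|u|}(t+i)}{\prod_{q\ne p}u_q!}\in\Q[t].
\]
The numerator has $|u|-u_p\ge0$ factors, and $c_0=1$.

\begin{lem}\label{lem:interp}
We have $a_{Np}=r_p^N\,B(N)$ for every integer $N\ge0$. Moreover,
\[
B(0)=a_0=\tau\qquad\text{and}\qquad B'(0)=\tau_p+\gamma_p .
\]
\end{lem}

\begin{proof}
By the multinomial theorem, $a_m$ is the sum of $\comb(v)\,r^v$ over all $v\in\Z_{\ge0}^P$ with $\sum_qv_q\,q=m$. In particular $a_0=\tau$.

Let $e_p$ be the $p$th basis vector of $\Z^P$. For $m=Np$, the vectors which occur are $v=u+Ne_p$ with $u\in K_p$ and $u_p\ge-N$. For these,
\[
\comb(v)=\frac{(N+|u|)!}{(N+u_p)!\,\prod_{q\ne p}u_q!}=c_u(N).
\]
The other $u\in K_p$ satisfy $u_p+1\le-N\le|u|$, by Lemma \ref{lem:cones}(1). So $t-N$ is a factor of $c_u(t)$, and $c_u(N)=0$. This proves the first claim, and $N=0$ gives $B(0)=\tau$.

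It remains to differentiate. If $u_p\ge0$, logarithmic differentiation gives
\[
c_u'(0)=\comb(u)\bigl(H(|u|)-H(u_p)\bigr).
\]
If $u_p<0$, then $t$ is one of the factors in the numerator of $c_u$. At $t=0$, the product of the others is
\[
(u_p+1)\cdots(-1)\cdot1\cdots|u|=(-1)^{u_p+1}(-u_p-1)!\,|u|! .
\]
Hence $c_u'(0)=\comb_p(u)$.
\end{proof}

\subsection{Dwork's criterion}

\begin{lem}[Dieudonn\'e--Dwork]\label{lem:dwork}
Let $S=\Z_\ell[[r_q]]_{q\ne p}$, and let $L\in\Q_\ell[[r_q]]_{q\ne p}$ have zero constant term. If $\ell L-\sigma(L)\in\ell S$, then $\exp(L)\in S$.
\end{lem}

\begin{proof}
Put $\phi=\exp(L)$ and $U=\exp(\ell L-\sigma(L))$, so that $\phi^\ell=\sigma(\phi)\,U$. Since $\ell^k/k!\in\ell\Z_\ell$ for all $k\ge1$, we have $U\in1+\ell S$.

Let $d\ge1$, and suppose inductively that the part $\psi$ of $\phi$ in degrees $<d$ lies in $S$. Write $\phi_d$ for the part in degree $d$. Modulo terms of degree $>d$, we have $\phi^\ell=\psi^\ell+\ell\phi_d$ and $\sigma(\phi)=\sigma(\psi)$. So $\ell\phi_d$ is the degree $d$ part of $\sigma(\psi)U-\psi^\ell$. This series lies in $\ell S$, because $\sigma(\psi)\equiv\psi^\ell\pmod{\ell S}$. Thus $\phi_d\in S$.
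\end{proof}

\subsection{Differentiating the congruence}\label{subsec:diff}

\begin{proof}[Proof of Theorem \ref{thm:int}]
Let $\ell$ be a prime, let $\sigma$ act trivially on $t$, and put
\[
E(t):=\sigma(\tau)\,B(\ell t)-\tau\,\sigma(B(t)).
\]
The coefficient of any given monomial $r^u$ in $E(t)$ is a polynomial $e(t)\in\Q[t]$. We have $e(0)=0$, since $B(0)=\tau$. For $N=\ell^s$, Lemma \ref{lem:interp} gives
\[
r_p^{\ell N}E(N)=\sigma(a_0)\,a_{\ell Np}-a_0\,\sigma(a_{Np}).
\]
So $e(\ell^s)\in\ell^{s+1}\Z$ for all $s\ge0$, by Proposition \ref{prop:cong}. Taking the limit in $\Q_\ell$, we find
\[
e'(0)=\lim_{s\to\infty}\frac{e(\ell^s)}{\ell^s}\in\ell\Z_\ell .
\]
In other words, every coefficient of
\[
E'(0)=\ell\,\sigma(\tau)\,B'(0)-\tau\,\sigma(B'(0))
\]
lies in $\ell\Z_\ell$.

The series $\tau\,\sigma(\tau)$ has integer coefficients and constant term $1$, so we may divide by it. This shows that $L:=B'(0)/\tau$ satisfies $\ell L-\sigma(L)\in\ell\,\Z_\ell[[K_p]]$. By Lemma \ref{lem:interp}, $L=(\tau_p+\gamma_p)/\tau$, which has zero constant term. Lemma \ref{lem:dwork} now shows that the coefficients of $\phi_p=\exp(L)$ lie in $\Z_\ell$. They are rational and $\ell$ is arbitrary, so $\phi_p\in\Z[[K_p]]$.

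Each $\phi_p$ has constant term $1$, and is therefore a unit of $\Z[[K_+]]$. Hence $\prod_p\phi_p^{u_p}\in\Z[[K_+]]$ for all $u\in\Z^P$. A reflexive polytope has the origin as its only interior lattice point, so Conjecture \ref{conj:int} follows.
\end{proof}

\appendix

\section{Complete intersections}\label{sec:ci}

The same argument proves the conjecture of Bleau--Sheridan on the `true mirror map' \cite[Conjecture B]{BS}, which we now state.

Let $P=P_1\sqcup\dots\sqcup P_n$ be a finite set indexing vectors $v_q\in M$. Let $\Delta_i$ be the convex hull of $0$ and the $v_q$ with $q\in P_i$. Assume that the Minkowski sum $\Delta=\sum_i\Delta_i$ satisfies $\Delta^\circ\cap M=\{0\}$. Fix an index $p$ with $v_p\ne0$; after renumbering, $p\in P_1$.

Define $K$, $K_{\ge0}$ and $K_p$ using the relation $\sum_qu_qv_q=0$, and let $u^{(i)}$ be the restriction of $u$ to $P_i$. Define $\tau$, $\tau_p$ and $\gamma_p$ as in the introduction, with two changes to the coefficient of $r^u$: replace $u$ by $u^{(1)}$, and multiply by $\prod_{i\ge2}\comb(u^{(i)})$.

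\begin{prop}
In this setting, $|u^{(1)}|\ge0$ for all $u\in K_p$, and
\[
\exp\bigl((\tau_p+\gamma_p)/\tau\bigr)\in\Z[[K_p]].
\]
\end{prop}

\begin{proof}
The nonzero lattice point $v_p\in\Delta$ lies on $\partial\Delta$. Choose a linear function $w$ with $w(v_p)=1$ and $w\le1$ on $\Delta$. For $q\in P_1$ we have $w(v_q)\le1$. For $q\notin P_1$ we have $v_p+v_q\in\Delta$, and hence $w(v_q)\le0$. So for $u\in K_p$,
\[
0=\sum_qu_q\,w(v_q)\le|u^{(1)}|.
\]

The polynomial $f=\prod_i\bigl(1-\sum_{q\in P_i}r_qx^{v_q}\bigr)$ is admissible, so Proposition \ref{prop:cong} applies to it. The coefficient $a_m$ of $1/f$ is the sum of $\prod_i\comb(u^{(i)})\,r^u$ over all $u\in\Z_{\ge0}^P$ with $\sum_qu_qv_q=m$. Put
\[
B(t)=\sum_{u\in K_p}c_{u^{(1)}}(t)\prod_{i\ge2}\comb(u^{(i)})\,r^u .
\]
The proof of Lemma \ref{lem:interp}, applied to the factor $c_{u^{(1)}}$, gives $a_{Nv_p}=r_p^NB(N)$, $B(0)=\tau$ and $B'(0)=\tau_p+\gamma_p$. These identities and Proposition \ref{prop:cong} are all that was used in Section \ref{subsec:diff} to prove that $\exp(B'(0)/\tau)$ is integral.
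\end{proof}

\end{document}
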